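\documentclass[10pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Zd}{\Z/2\Z}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Wnr}{W_{\mathrm{nr}}}
\newcommand{\fdiag}[1]{\langle #1\rangle}
\newcommand{\pfis}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\To}{\longrightarrow}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\bar}{\overline}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

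\title{Mixed products of hermitian forms\\ and the failure of purity for Witt groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\textbf{Abstract:} The purity problem for Witt groups asks whether a Witt class
over the function field of a regular scheme, unramified in codimension one,
always comes from a symmetric bundle on the whole scheme. The answer is known to be
positive up to dimension four. We show that it is negative in dimension five.
The counterexample is an explicit quadratic form of rank four on the product of an
affine conic and two affine quadric surfaces, and it can be defined over $\Q$.

We first isolate an obstruction with values in $\Zd$, which counts closed points
on a fivefold. We then multiply two hermitian forms over two different quadratic
algebras, and show that a suitable twisted trace form of the product is unramified
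and has non-zero obstruction.

We deduce counterexamples on smooth projective fivefolds, and on smooth affine
rational varieties over every field of characteristic not $2$.

MSC classes: 11E81 (primary), 19G12, 11E39 (secondary).

\section*{Introduction}

\subsection*{From local to global purity}

Let $X$ be a regular integral scheme on which $2$ is invertible. A Witt class over
the function field of $X$ is \emph{unramified} if it comes from $W(\Oc_{X,x})$ for
every point $x$ of codimension one. Such classes form a group $\Wnr(X)$, which can be
studied with residues and Galois cohomology. The Witt group $W(X)$ of symmetric
bundles maps to it, and we say that \emph{purity holds} for $X$ if
\[ W(X)\To \Wnr(X) \]
is surjective. The purity problem asks whether this is always the case.

It goes back to Colliot-Th\'el\`ene and Sansuc (\cite{CTS}), who proved purity
in dimension at most two. Ojanguren, Parimala, Sridharan and Suresh (\cite{OPSS})
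treated affine schemes of dimension three. Ojanguren and Panin (\cite{OP}) treated
regular local rings containing a field, so for a smooth variety the problem
is of a purely global nature. Balmer and Walter (\cite{BW}) then related $W(X)$ to the
cohomology of the Gersten--Witt complex by a spectral sequence. It gives purity in
dimension at most four, and shows that the first possible obstruction is a differential
from degree $0$ to degree $5$.

Several neighbouring statements are known to be false. The map $W(X)\to \Wnr(X)$ need
not be injective, even for complex varieties (Totaro, \cite{Tot}). Purity fails for
$\mathrm{PGL}_p$-torsors, and for the second step of the cohomological filtration of the
Witt group (Parimala and Sridharan, \cite{PS}; Antieau and Williams, \cite{AW}).
These results do not provide an unramified class outside the image of $W(X)$, and to our
knowledge no such class has been found in any dimension.

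We give one in the smallest dimension which was left open. On the smooth affine fivefold over $\Q$
defined by
\[ x_1^2-2y_1^2=1,\qquad x_2^2+y_2^2+z_2^2=1,\qquad x_3^2+y_3^2+2z_3^2=1, \]
the class of the form
\[ \fdiag{(1+x_2)(1+x_3)}\otimes\fdiag{1,1}\otimes\fdiag{1,-2(1+x_1)} \]
is unramified, and does not come from any symmetric bundle. This is a special case of
Theorem \ref{thm_main}.

\subsection*{The idea of the construction}

We borrow our main tool from Garrel's work on mixed Witt rings (\cite{Gar}). There, the
product of two hermitian forms over an algebra with involution is first formed over the tensor
square of the algebra, and then brought down to the base field. The resulting
quadratic forms are identified with twisted trace forms (\cite[\S 3.4]{Gar}). We use the
same procedure for two quadratic algebras $K(\sqrt{d_2})$ and $K(\sqrt{d_3})$, and we do not
need the ring structure itself. The product is then a hermitian form over their tensor product, in which the element
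$\theta=\sqrt{d_2}\sqrt{d_3}$ is symmetric. So we get a family of trace forms $T_c$,
indexed by the elements $c$ of the \emph{third} quadratic algebra $K(\theta)$.

We apply this to two hermitian line bundles on two affine quadric surfaces. The untwisted form $T_1$
is a tensor product of two alternating planes, and its Witt class is that of a rational point on the
product of the surfaces. Tensor products of alternating bundles are a classical source of
non-trivial classes which vanish at the generic point. What matters here is that $T_1$ belongs to
the family $T_c$. We can let $c$ vary along the conic of elements of norm $1$ in $K(\theta)$, in such a
way that $T_c$ degenerates at a single point, with residue $T_1$. The generic value of $T_c$
is then unramified, because the residue vanishes generically. It cannot be extended, because
the residue is the class of one rational point, while all points at infinity have even degree.

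\subsection*{Content of the article}

The first part is about the obstruction. Section \ref{sec_supp} lists the results on Witt groups with
supports that we use; they are due to Balmer, Walter, Gille and Nenashev. In Section \ref{sec_par}
we combine them with a standard parity argument based on Serre duality, and get a criterion for the
failure of purity on a fivefold (Proposition \ref{prop_obstruction}).

The second part is about products of hermitian forms. Section \ref{sec_trace} defines and
diagonalizes the forms $T_c$. Section \ref{sec_quad} constructs the hermitian line bundles and
identifies $T_1$ with the class of a point (Proposition \ref{prop_point}).

The third part contains the counterexamples: affine fivefolds in Section \ref{sec_five}
(Theorem \ref{thm_main}), varieties over an arbitrary field in Section \ref{sec_fields}
(Corollary \ref{cor_fields}), and projective fivefolds in Section \ref{sec_proj}
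(Theorem \ref{thm_proj}).

\subsection*{Perspectives}

Dimension five is optimal when the base field is allowed to vary. Over an algebraically closed
field, our examples start in dimension seven and are not projective. We do not decide what happens
there in dimensions five and six, or for projective varieties.

\subsection*{Preliminaries and conventions}

All fields have characteristic not $2$. A variety is an integral quasi-projective
scheme over a field, and $K(X)$ is the function field of a $K$-variety $X$. We write $X^{(p)}$ for the
set of points of codimension $p$. A class in $W(K(X))$ \emph{extends to $X$} if it lies in the
image of $W(X)$.

Diagonal forms are written $\fdiag{a_1,\dots,a_n}$, and $\pfis{a_1,\dots,a_n}$ is the tensor
product of the forms $\fdiag{1,-a_i}$. The quaternion algebra with slots $a$ and $b$ is $(a,b)$. When it
is a division algebra, every closed point of its conic has even degree.

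\section{An obstruction to purity in dimension five}

In this part $X$ is a smooth variety over a field $K$.

\subsection{Witt groups with supports}\label{sec_supp}

Let $\Dc(X)$ be the bounded derived category of vector bundles on $X$, with its usual duality
$P\mapsto P^\vee$. Let $\Dc_Z(X)$ be the subcategory of complexes with cohomology supported in a closed
subset $Z$, and $\Dc^p(X)$ that of complexes with support of codimension at least $p$. We write $W^i$
for Balmer's Witt groups of a triangulated category with duality, so $W^0(\Dc(X))=W(X)$
(\cite{Bal1,Bal2}). We use the following facts.

\begin{enumerate}[label=(W\arabic*)]
\item \emph{Localization} (\cite{Bal1}). For a thick subcategory $\mathcal{A}\subset\mathcal{B}$
stable under duality, among the categories above, there is a natural long exact sequence
\[ W^i(\mathcal{A})\To W^i(\mathcal{B})\To W^i(\mathcal{B}/\mathcal{A})
\stackrel{\partial}{\To} W^{i+1}(\mathcal{A}). \]
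If a symmetric morphism of $\mathcal{B}$ becomes invertible in $\mathcal{B}/\mathcal{A}$, then
$\partial$ sends its class to the class of its cone.

\item \emph{Graded pieces} (\cite[\S\S 6--7]{BW}). The quotient $\Dc^p(X)/\Dc^{p+1}(X)$ is the direct
sum, over $x\in X^{(p)}$, of the categories of perfect complexes over $\Oc_{X,x}$ with cohomology of
finite length. Its group $W^i$ vanishes unless $i\equiv p \pmod 4$, and for $p=i=0$ it is $W(K(X))$.

\item \emph{Excision and d\'evissage} (\cite{Gil}). If $V\subset X$ is an open set containing $Z$, then
restriction gives $W^i(\Dc_Z(X))\simeq W^i(\Dc_Z(V))$. If $Z$ is a smooth divisor with a
global equation $w$, then $W^1(\Dc_Z(X))\simeq W(Z)$. At the generic point of $Z$, the resulting map
$W(X\setminus Z)\to W(Z)$ is, up to sign, the second residue with respect to $w$.

\item \emph{Products} (\cite{GN}). The tensor product of complexes defines pairings
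\[ W^i(\Dc_Z(X))\times W^j(\Dc_{Z'}(X'))\To W^{i+j}(\Dc_{Z\times Z'}(X\times X')), \]
compatible with enlarging the supports.

\item \emph{Truncation} (\cite{Bal1,Bal2}). Suppose that a bounded complex $P$ of vector bundles has a
symmetric form which is an isomorphism of complexes $P\to P^\vee$. Then $P$ has the same class in $W(X)$
as its term of degree $0$. This is the reduction along the sublagrangian formed by the terms of positive degree.
\end{enumerate}

In particular we have an exact sequence
\begin{equation}\label{eq_boundary}
W(X)\To W(K(X))\stackrel{\partial}{\To} W^1(\Dc^1(X)).
\end{equation}
Applying the same sequence to the local rings at the points of codimension one, we see that $\alpha\in W(K(X))$ is
unramified exactly when $\partial\alpha$ vanishes in $W^1(\Dc^1(X)/\Dc^2(X))$.

\begin{rem}\label{rem_four}
By (W2), the group $W^1(\Dc^p(X)/\Dc^{p+1}(X))$ vanishes for $p=2,3,4$. So if $\alpha$ is unramified, then
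$\partial\alpha$ comes from $W^1(\Dc^5(X))$. This is the proof in \cite{BW} that purity holds in
dimension at most four.
\end{rem}

\subsection{Counting points modulo two}\label{sec_par}

Let $n=\dim X$. For $P\in\Dc^n(X)$ the cohomology sheaves $\mathcal{H}^i(P)$ have finite support,
and we set
\[ \nu(P)=\sum_i \dim_K\Gamma(X,\mathcal{H}^i(P))\in\Zd. \]
This is additive on exact triangles, and $\nu(P^\vee)=\nu(P)$ by local duality. The underlying object
of a metabolic space is an extension of a shift of $A^\vee$ by some object $A$. Therefore $\nu$ induces
morphisms
\[ \nu: W^i(\Dc^n(X))\To\Zd. \]
Closed points of even degree do not contribute to $\nu$.

\begin{lem}\label{lem_serre}
Suppose that $X$ is projective and that its canonical bundle is a square in $\Pic(X)$. If
$\eps\in W^i(\Dc^n(X))$ has trivial image in $W^i(\Dc(X))$, then $\nu(\eps)=0$.
\end{lem}

\begin{proof}
Write $\omega_X\simeq L^{\otimes 2}$. By Serre duality, $\chi(X,A^\vee\otimes L)=(-1)^n\chi(X,A\otimes L)$
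for all $A\in\Dc(X)$. So $\chi(X,P\otimes L)$ is even when $P$ underlies a metabolic space, and
its parity defines a morphism $W^i(\Dc(X))\to\Zd$. On complexes with finite support this morphism is $\nu$.
\end{proof}

\begin{defi}
We say that $X$ is even at infinity if it is a dense open subset of a smooth projective variety $\bar{X}$
such that $\omega_{\bar{X}}$ is a square in $\Pic(\bar{X})$, and all closed points of
$\bar{X}\setminus X$ have even degree over $K$.
\end{defi}

We can now state our criterion.

\begin{prop}\label{prop_obstruction}
Suppose that $X$ has dimension five and is even at infinity. Let $\alpha\in W(K(X))$, and suppose that
$\partial\alpha\in W^1(\Dc^1(X))$ is the image of a class $\eps\in W^1(\Dc^5(X))$ with $\nu(\eps)=1$. Then
$\alpha$ is unramified and does not extend to $X$.
\end{prop}

\begin{proof}
Since $\partial\alpha$ comes from $\Dc^5(X)\subset\Dc^2(X)$, the class $\alpha$ is unramified.

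Suppose that $\alpha$ extends. Then $\eps$ vanishes in $W^1(\Dc^1(X))$ by (\ref{eq_boundary}). For
$p=1,2,3$, the kernel of
\[ W^1(\Dc^{p+1}(X))\To W^1(\Dc^p(X)) \]
is the image of $W^0(\Dc^p(X)/\Dc^{p+1}(X))$, which is zero by (W2). So $\eps$ already vanishes in
$W^1(\Dc^4(X))$, and $\eps=\partial\beta$ for some $\beta\in W^0(\Dc^4(X)/\Dc^5(X))$.

By (W2) again, this last group is a direct summand of the corresponding group for $\bar{X}$. So $\beta$ is the
restriction of some $\bar{\beta}\in W^0(\Dc^4(\bar{X})/\Dc^5(\bar{X}))$. The class
$\partial\bar{\beta}\in W^1(\Dc^5(\bar{X}))$ restricts to $\eps$ on $X$. The points of $\bar{X}\setminus X$
have even degree, so $\nu(\partial\bar{\beta})=\nu(\eps)=1$.

On the other hand, $\partial\bar{\beta}$ vanishes in $W^1(\Dc^4(\bar{X}))$, hence in $W^1(\Dc(\bar{X}))$. This
contradicts Lemma \ref{lem_serre}.
\end{proof}

\section{Mixed products over quadratic algebras}

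In this part we construct the symmetric bundles to which the criterion will be applied.

\subsection{Twisted trace forms}\label{sec_trace}

Let $R$ be a commutative $K$-algebra and $d\in K^\times$. We write $R[j]$ for the algebra $R\oplus Rj$ with
$j^2=d$, endowed with the involution $\bar{j}=-j$, and $s:R[j]\to R$ for the coefficient of $j$. A
\emph{hermitian line} over $R[j]$ is an invertible $R[j]$-module $N$ with a regular hermitian form $h$,
linear in the second variable. Since $s(\bar{a})=-s(a)$, the form $s\circ h$ is alternating on the $R$-module
$N$, which is projective of rank two. It is regular: on a local basis $(e,ej)$ it takes the value $h(e,e)\in R^\times$.

Now take $d_2,d_3\in K^\times$, and for $i=2,3$ a hermitian line $(N_i,h_i)$ over $R[j_i]$, where $j_i^2=d_i$.
Their product
\[ (N,h)=(N_2\otimes_R N_3,\ h_2\otimes h_3) \]
is a hermitian module over $R[j_2]\otimes_R R[j_3]$, for the involution which changes the sign of both $j_2$ and $j_3$.
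The symmetric elements of this algebra form the subalgebra $R[\theta]$, where
\[ \theta=j_2j_3,\qquad \theta^2=d_1:=d_2d_3. \]
The linear form $s_2\otimes s_3$ is the coefficient of $\theta$ in the basis $(1,\theta,j_2,j_3)$, and it is invariant
under the involution.

\begin{defi}
For $c\in R[\theta]$, the trace form of $h_2\otimes h_3$ twisted by $c$ is the symmetric $R$-bilinear form on
$N$ given by
\[ T_c(v,w)=(s_2\otimes s_3)\big(c\,h(v,w)\big). \]
\end{defi}

Thus $T_1=(s_2\circ h_2)\otimes(s_3\circ h_3)$ is regular, and $T_c(v,w)=T_1(v,cw)$. So $T_c$ is regular wherever $c$
is invertible. The next computation is the analogue of the formula for the product of two anti-hermitian
forms over a quaternion algebra in \cite[\S 3.5]{Gar}.

\begin{lem}\label{lem_diag}
Suppose that $R$ is a field and that $h_i=\fdiag{a_i}$ with $a_i\in R^\times$. Let $c=y+m\theta$ with $y,m\in R$, and
assume that $m$ and $n=y^2-d_1m^2$ are non-zero. Then
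\[ T_c\simeq\fdiag{a_2a_3}\otimes\fdiag{1,-d_2}\otimes\fdiag{m,-mn}. \]
\end{lem}

\begin{proof}
The decomposition $N=R[\theta]\oplus j_2R[\theta]$ is orthogonal, because $s_2\otimes s_3$ vanishes on $j_2R[\theta]$.
In the basis $(1,\theta)$ of the first summand, the matrix of $T_c$ is
\[ a_2a_3\begin{pmatrix} m & y\\ y & d_1m\end{pmatrix}, \]
so this summand is $\fdiag{a_2a_3}\otimes\fdiag{m,-mn}$. As $\bar{j_2}j_2=-d_2$, the second summand is the first one scaled by $-d_2$.
\end{proof}

\subsection{Hermitian lines on affine quadrics}\label{sec_quad}

For $d,t\in K^\times$, let $S(d,t)\subset\A^3$ be the smooth surface
\[ x^2-t(y^2-dz^2)=1. \]
It contains the rational point $o=(1,0,0)$. Let $R$ be its coordinate ring, and put $w=y+zj\in R[j]$, so that
\begin{equation}\label{eq_surface}
(x-1)(x+1)=t\,w\bar{w}.
\end{equation}

\begin{lem}\label{lem_line}
The ideal $N=(1+x,w)$ of $R[j]$, with the form $h(a,b)=\bar{a}b/(1+x)$, is a hermitian line. Its generic
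value is isometric to $\fdiag{1+x}$. Seen as a section of the vector bundle $N$ of rank two on $S(d,t)$, the element $w$ has the reduced
point $o$ as its zero scheme.
\end{lem}

\begin{proof}
The surface is covered by the open sets $x\neq -1$ and $x\neq 1$.

On the first one, $N$ is free over $R[j]$ on the element $1$, and $h(1,1)=1/(1+x)$ is a unit. This also gives the
generic value. In the basis $(1,j)$ the section $w$ has coordinates $(y,z)$, and these two functions define the reduced point $o$ on this open set.

On the second one, $N$ is generated by $w$ because of (\ref{eq_surface}), and $w$ is not a zero divisor since $w\bar{w}\neq 0$. So $w$ is a basis of
$N$ over $R[j]$, and it vanishes nowhere. Finally $h(w,w)=(x-1)/t$ is a unit there.
\end{proof}

Take two such surfaces $S_i=S(d_i,t_i)$ for $i=2,3$, with their hermitian lines $(N_i,h_i)$, sections $w_i$ and points $o_i$.
Let $F=S_2\times S_3$ and $o_F=(o_2,o_3)$. Pulling back the two lines to $F$ and multiplying them, we get a vector bundle $N$
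of rank four, with its endomorphism $\theta$ and its form $T_1$.

\begin{prop}\label{prop_point}
The class of $(N,T_1)$ in $W(F)$ is the image of a class $\kappa\in W^0(\Dc_{o_F}(F))$ with $\nu(\kappa)=1$.
\end{prop}

\begin{proof}
We use the usual self-duality of Koszul complexes (see for instance \cite{BG}). Let $b_i=s_i\circ h_i$, and consider the complex on $S_i$
\[ P_i:\qquad \Oc\, e_i\To N_i\To\Oc\, f_i \]
in degrees $-1,0,1$, with differentials $e_i\mapsto w_i$ and $v\mapsto b_i(w_i,v)f_i$. It is the Koszul
complex of the section $w_i$. By Lemma \ref{lem_line}, its only cohomology is the residue field $K$ at $o_i$.

Extend $b_i$ to $P_i$ by $b_i(e_i,f_i)=b_i(f_i,e_i)=1$. This is a morphism of complexes $P_i\otimes P_i\to\Oc$. It is anti-symmetric in
the graded sense, and it identifies $P_i$ with $P_i^\vee$ in each degree.

The external tensor product $P$ of $P_2$ and $P_3$ therefore carries a symmetric form which is an isomorphism of complexes. Its only cohomology is
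the residue field $K$ at $o_F$, so it defines a class $\kappa\in W^0(\Dc_{o_F}(F))$ with $\nu(\kappa)=1$. The term of degree $0$ of $P$ is the orthogonal sum of
$(N,T_1)$ and of the hyperbolic plane spanned by $e_2\otimes f_3$ and $f_2\otimes e_3$. We conclude by (W5).
\end{proof}

\section{The counterexamples}

\subsection{Affine fivefolds}\label{sec_five}

We fix $d_2,d_3,t_2,t_3\in K^\times$, we put $d_1=d_2d_3$, and we make the following assumption:
\begin{equation}\label{eq_hyp}\tag{H}
d_1\notin K^{\times 2},\quad\text{and $(d_2,t_2)$ and $(d_3,t_3)$ are division algebras.}
\end{equation}

\begin{ex}\label{ex_fields}
Over $\Q$ we may take $d_2=-1$, $d_3=-2$ and $t_2=t_3=-1$, which gives the fivefold of the introduction. If $(a,b)$ is a division algebra and
$ab$ is not a square, we may take $d_2=t_3=a$ and $d_3=t_2=b$. Such data also exist over every global field and every non-archimedean local field,
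since these have at least four square classes and none of their quadratic extensions has a surjective norm.
\end{ex}

Let $C$ be the affine conic $x_1^2-d_1y_1^2=1$, with its rational point $o_1=(1,0)$, and let
\[ X=C\times F=C\times S_2\times S_3. \]
The coordinates on $S_i$ are $x_i,y_i,z_i$. Let $\bar{X}=\bar{C}\times\bar{S}_2\times\bar{S}_3$ be the product of the projective closures of the three
factors.

\begin{lem}\label{lem_even}
The compactification $\bar{X}$ makes $X$ even at infinity.
\end{lem}

\begin{proof}
The three closures are smooth quadrics. We have $\omega_{\bar{C}}\simeq\Oc(-2o_1)$ and $\omega_{\bar{S}_i}\simeq\Oc(-2)$, so $\omega_{\bar{X}}$ is a square.
The boundary of $C$ is $\Spec K(\sqrt{d_1})$, and the boundary of $S_i$ is the conic of $(d_i,t_i)$. By (\ref{eq_hyp}), all their closed points
have even degree. Every closed point of $\bar{X}\setminus X$ lies above one of these points.
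\end{proof}

\begin{thm}\label{thm_main}
Under assumption \textup{(\ref{eq_hyp})}, the class
\[ \pi=\fdiag{(1+x_2)(1+x_3)}\otimes\pfis{d_2,\,2(1+x_1)}\in W(K(X)) \]
is unramified on the smooth affine fivefold $X$, and does not extend to $X$. It does not even extend to an open set $U\subset X$, if all
closed points of $X\setminus U$ have even degree.
\end{thm}

\begin{proof}
We pull back $N$, $\theta$ and $T_1$ from $F$ to $X$, and we consider the twisted trace form $T_u$ on $N$, where
\[ u=y_1+m\theta,\qquad m=\frac{x_1-1}{d_1}. \]
The equation of $C$ shows that the norm of $u$ is
\[ n=y_1^2-d_1m^2=2m. \]
So $T_u$ is regular outside the divisor $Z=\{o_1\}\times F$.

\emph{The generic value of $T_u$.} By Lemmas \ref{lem_diag} and \ref{lem_line}, it is
\[ \fdiag{(1+x_2)(1+x_3)}\otimes\fdiag{1,-d_2}\otimes\fdiag{m,-2}. \]
Since $m(1+x_1)=y_1^2$, we have $\fdiag{m,-2}\simeq\fdiag{-2}\otimes\fdiag{1,-2(1+x_1)}$. So the generic value of $T_u$ is
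$\alpha=\fdiag{-2}\pi$, and it is enough to prove the theorem for $\alpha$.

\emph{The boundary of $T_u$.} Let $\phi:N\to N^\vee$ be the isomorphism defined by $T_1$, so that $T_u$ corresponds to $\phi u$. By (W1), $\partial\alpha$ is the image of
the class
\[ \delta\in W^1(\Dc_Z(X)) \]
of the cone of $\phi u$. By (W3) we may compute $\delta$ on $C'\times F$, where $C'\subset C$ is the open set $x_1\neq -1$. On $C'$ the function $y_1$ generates the
ideal of $o_1$, and
\[ u=y_1u_0,\qquad u_0=1+\frac{y_1}{1+x_1}\,\theta. \]
The element $u_0$ is invertible, of norm $2/(1+x_1)$, and $u_0\equiv 1$ modulo $y_1$.

The cone of $\phi u$ is thus the sheaf $N^\vee/y_1N^\vee$, and its symmetric structure is the linking form
\[ (\lambda,\mu)\longmapsto\mu\big(y_1^{-1}u_0^{-1}\phi^{-1}\lambda\big), \]
with values in $y_1^{-1}\Oc/\Oc$. This form does not change if we replace $u_0$ by $1$. Hence $\delta$ is also the class of the cone of $y_1\phi$. In other words
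\[ \delta=\pm\,\gamma\times[N,T_1], \]
where $\gamma\in W^1(\Dc_{o_1}(C'))$ is the class of the cone of $y_1:\Oc\to\Oc$.

\emph{Conclusion.} By Proposition \ref{prop_point} and (W4), $\delta$ is the image of the class $\eps=\pm\,\gamma\times\kappa$, which is supported at the rational point $(o_1,o_F)$. By
(W3), we can view $\eps$ in $W^1(\Dc^5(X))$, and its image in $W^1(\Dc^1(X))$ is $\partial\alpha$. The complex underlying $\eps$ has the residue field $K$ as its only cohomology, so $\nu(\eps)=1$.

Now let $U$ be $X$ itself, or any open set as in the statement. It contains the rational point $(o_1,o_F)$, so the restriction of $\eps$ to $U$ still satisfies $\nu(\eps)=1$. It is even at infinity by
Lemma \ref{lem_even}. Proposition \ref{prop_obstruction} shows that $\alpha$ is unramified on $U$ and does not extend to $U$.
\end{proof}

By Remark \ref{rem_four}, there is no such example in lower dimension.

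\begin{rem}
The counterexample can also be written as a Pfister form. Put $a_1=2(1+x_1)$, $a_2=1+x_2$, $a_3=1+x_3$ and $q=\pfis{d_2,a_1}$. Since $a_1=(1+x_1)^2-d_1y_1^2$, we also have
$q\simeq\pfis{d_3,a_1}$. The class $\fdiag{a_1}$ extends to $X$, because the divisor of $a_1$ is divisible by $2$. For $i=2,3$ the class $\fdiag{a_i}\pfis{d_i}$ extends, as the generic value of
$\frac12(h_i+\bar{h}_i)$ on $N_i$. So $q$, $\fdiag{a_2}q$ and $\fdiag{a_3}q$ all extend, and
\[ \pfis{d_2,a_1,a_2,a_3}=q-\fdiag{a_2}q-\fdiag{a_3}q+\pi \]
is unramified and does not extend.
\end{rem}

\subsection{Arbitrary base fields}\label{sec_fields}

Assumption (\ref{eq_hyp}) cannot hold over a finite or an algebraically closed field, but we can treat the parameters as variables.

\begin{coro}\label{cor_fields}
For every field $k$ of characteristic not $2$ and every $n\geqslant 7$, there is a smooth affine rational $k$-variety of dimension $n$ for which purity fails.
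\end{coro}

\begin{proof}
Let $K=k(a,b)$, with $d_2=t_3=a$ and $d_3=t_2=b$. Then (\ref{eq_hyp}) holds. The equations of $X$ define a smooth affine morphism
\[ \mathcal{X}\To\Spec k[a^{\pm1},b^{\pm1}] \]
with geometrically integral fibres and generic fibre $X$. The $k$-variety $\mathcal{X}$ has dimension seven. It is rational, since $X$ is a product of quadrics with rational points.

A point of codimension one of $\mathcal{X}$ either lies in $X$, or is the generic point of a fibre. In the first case $\pi$ is unramified there by Theorem \ref{thm_main}. In the second case the
diagonal entries of $\pi$ are units. So $\pi\in\Wnr(\mathcal{X})$. It does not extend to $\mathcal{X}$, since it does not extend to $X$.

For $n>7$ we take $\mathcal{X}\times\A^{n-7}$. This has the same Witt group as $\mathcal{X}$ by Karoubi's homotopy invariance theorem (\cite{Kar}), and the Witt group of a field injects into that of a purely transcendental extension.
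\end{proof}

\subsection{Projective fivefolds}\label{sec_proj}

The class $\pi$ may be ramified along $\bar{X}\setminus X$. We remove this ramification with coverings of the type used by Bloch and Gieseker (\cite{BlG}), and we twist them generically so that the obstruction survives.

Let $U=\Spec R$ be a smooth affine variety over a field $E$, and let $f\in R^\times$. We write $U_f$ for the \'etale double covering $w^2=sf$ of $U_{E(s)}$, where $s$ is an indeterminate. Its coordinate ring is the localization of
$R[w]$ at the non-zero polynomials in $s=w^2/f$ with coefficients in $E$. So $U_f$ is a smooth affine $E(s)$-variety with function field $E(U)(w)$.

\begin{lem}\label{lem_cover}
If the pull-back of $\alpha\in W(E(U))$ extends to $U_f$, then $\alpha$ extends to $U$.
\end{lem}

\begin{proof}
An extension to $U_f$ is already given by a class $\xi$ over the ring $R[w,w^{-1},g(w^2/f)^{-1}]$, for some $g\in E[s]$ with $g(0)\neq0$. Let
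\[ V=\Spec R[w,g(w^2/f)^{-1}]. \]
The divisor $w=0$ in $V$ is the whole of $U$, and $\xi\in W(V\setminus U)$. Apply the map $W(V\setminus U)\to W(U)$ of (W3) to $\fdiag{w}\xi$. Up to sign, the generic value of the result is the second residue of
$\fdiag{w}\alpha$, which is $\alpha$.
\end{proof}

\begin{thm}\label{thm_proj}
Suppose that \textup{(\ref{eq_hyp})} holds over $K$. Over the rational function field $K'=K(e,s_1,\dots,s_5)$, there is a smooth projective geometrically integral fivefold for which purity fails.
\end{thm}

\begin{proof}
Assumption (\ref{eq_hyp}) still holds over $K(e)$ and over $K'$. Let $\bar{Y}$ be one of the three factors of $\bar{X}_{K(e)}$. We drop the index of its coordinates, and call $v$ the homogenizing one. Consider the
linear forms
\[ \ell_0=v,\qquad \ell_1=v+ey,\qquad \ell_2=v+ez, \]
where $\ell_2$ is only used for the two surfaces.

On the conic, $\ell_0$ and $\ell_1$ cut out two distinct points of degree two, with residue fields generated by $\sqrt{d_1}$ and $\sqrt{d_1+e^2}$. On the surface $\bar{S}(d,t)$, the forms $\ell_j$ cut out the conics of the quadratic forms
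\[ \fdiag{1,-t,td},\qquad\fdiag{1,-t-e^2,td},\qquad\fdiag{1,-t,td-e^2}. \]
These are anisotropic, as we see by reducing modulo $e$. Their pairwise intersections are given by the non-degenerate binary forms
\[ \fdiag{1,td},\qquad\fdiag{1,-t},\qquad\fdiag{1,-t(1-d)-e^2}, \]
so they are transversal. The three conics have no common point. In all cases, $\prod_j\ell_j=0$ is thus a divisor with simple normal crossings on $\bar{Y}$, and its closed points have even degree.

The quotients $\ell_j/\ell_0$ with $j>0$, taken on the three factors, give five functions $f_1,\dots,f_5$. Let $Y'$ be the normalization of $\bar{Y}_{K'}$ in the extension obtained by adjoining $\sqrt{s_if_i}$, for the functions $f_i$ which belong to
$\bar{Y}$. Near a point where $\ell_k\neq0$, it is obtained by adjoining square roots of constant multiples of the $\ell_j/\ell_k$ for $j\neq k$. By the normal crossings condition, $Y'$ is smooth. It is geometrically integral, because the divisors of the $f_i$ are independent modulo $2$. It has
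ramification index two along $\ell_0=0$.

Let $X'$ be the product of the three varieties $Y'$. It is a smooth projective geometrically integral fivefold, finite and flat over $\bar{X}_{K'}$. Let $\pi'$ be the pull-back of $\pi$.

A point of codimension one of $X'$ lies above a point of codimension one of $\bar{X}_{K'}$. If that point is in $X_{K'}$, then $\pi'$ is unramified there by Theorem \ref{thm_main}. Otherwise the ramification index is two, so all the diagonal entries of $\pi'$ have even valuation. Hence
$\pi'\in\Wnr(X')$.

Let $U\subset X_{K(e)}$ be the affine open set where none of the $\ell_j$ vanishes. The closed points of its complement have even degree, so $\pi$ does not extend to $U$ by Theorem \ref{thm_main}. The $f_i$ are units on $U$, and the part of $X'$ above $U$ is
$(\cdots(U_{f_1})_{f_2}\cdots)_{f_5}$. By five applications of Lemma \ref{lem_cover}, $\pi'$ does not extend to this open subset of $X'$. So it does not extend to $X'$.
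\end{proof}

\end{document}
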